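\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\tph}{\tilde\varphi}
\newcommand{\aug}{\epsilon}
\newcommand{\Spin}{\mathit{Spin}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

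\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{example}[theo]{Example}

\numberwithin{equation}{section}

\begin{document}

\title[The fixed point property]{The fixed point property for homogeneous spaces and their products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\section{Introduction}

In his thesis \cite{ON74} O'Neill asked which Grassmannians have the \emph{fixed point property} (FPP), meaning that every continuous self-map has a fixed point. Glover and Homer \cite{GH82} widened the question to flag manifolds, among them
\begin{align*}
F_\C(n_1,\ldots,n_k)&=U(n)/U(n_1)\times\cdots\times U(n_k),\\
F_\HH(n_1,\ldots,n_k)&=Sp(n)/Sp(n_1)\times\cdots\times Sp(n_k),
\end{align*}
where $n=n_1+\cdots+n_k$. They found a necessary condition on the $n_i$ and conjectured that it is sufficient. Through the Lefschetz theorem the problem leads to endomorphisms of cohomology rings, which were studied for instance in \cite{Ho84}, \cite{HH84}, \cite{Pa86} and \cite{DHZ}. Lin \cite{Li26} has recently settled the case of Grassmannians. He also decided the question for the flag manifolds of the exceptional real groups, and of the groups with restricted root system $B$, $C$, $D$ or $BC$.

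A homogeneous space of a group which is not simple is often a product, and so one also meets the question of Kuratowski \cite{Ku30}: does a product of two spaces with the FPP have the FPP? Husseini \cite{Hu77} showed that this can fail for closed manifolds. The case of the square of a closed manifold is discussed in \cite{KS17} and is listed as open in \cite{Li26}, where Lin asks what happens for homogeneous spaces and for flag manifolds.

We determine here all simply connected compact homogeneous spaces with the FPP (Theorem~\ref{theo:class}). They are exactly the products of spaces from the following list:
\begin{enumerate}[\indent(i)]
\item $F_\C(n_1,\ldots,n_k)$, where the $n_i$ are distinct and at most one is odd;
\item $F_\HH(n_1,\ldots,n_k)$, where the $n_i$ are distinct;
\item $G_2/SO(4)$, $F_4/\Spin(9)$, $E_6/\Spin(10)U(1)$ and $E_8/(\Spin(16)/\Z_2)$;
\item $F_4/Sp(3)Sp(1)$, $E_6/SU(6)Sp(1)$, $E_7/\Spin(12)Sp(1)$ and $E_8/E_7Sp(1)$.
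\end{enumerate}
Equivalently, $G/K$ has the FPP if and only if $K$ has maximal rank, $K$ is its own normalizer, and the Betti numbers satisfy $\sum_j(-1)^jb_{2j}\neq0$. Families (i) and (ii) are those predicted by Glover and Homer. The spaces $F_4/\Spin(9)$ and $E_6/\Spin(10)U(1)$ already occur in \cite{Li26}.

Products are handled by a theorem in which homogeneity plays no role (Theorem~\ref{theo:product}). Kuratowski's question has a positive answer for two closed manifolds as soon as \emph{one} of them has a compact universal cover without odd rational cohomology. Nothing is required of the other factor. This answers Lin's question for all homogeneous spaces of compact connected Lie groups, simply connected or not, and hence for all real and complex flag manifolds. The proof rests on a trace formula for families of endomorphisms of a commutative Artinian algebra.

For a simple group $G$ we view cohomology classes of $G/K$ as functions on a finite set, the orbit of a Coxeter eigenvector modulo the Weyl group of $K$. An endomorphism which is non-zero in positive degrees then becomes, after rescaling, a self-map of this set, and its trace counts fixed points. For Grassmannians the lifting behind this step is the passage to quantum cohomology used in \cite{Li26}.

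\medskip

Section~\ref{sec:nielsen} collects what we need from Nielsen theory. The trace formula is proved in section~\ref{sec:trace} and applied to products in section~\ref{sec:products}. In section~\ref{sec:coxeter} we set up the restriction to the Coxeter orbit. It is used in section~\ref{sec:typeA} for the families (i) and (ii), and in section~\ref{sec:exceptional} for the spaces (iii) and (iv). Section~\ref{sec:class} shows that the list is complete.


\section{Lefschetz numbers and the obstruction class}\label{sec:nielsen}

We begin with two converses of the Lefschetz theorem, taken from \cite{We42}, \cite{Ji83} and \cite{FH81}.

\medskip

All manifolds are smooth, closed and connected. Cohomology has rational coefficients unless others are shown, and $L(f)$ is the Lefschetz number of a self-map $f$. A retract of a space with the FPP has the FPP. In dimension at most $2$ only the point and $\R P^2$ have the FPP: spheres have antipodal maps, and the other surfaces retract onto a circle.

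\begin{lem}\label{lem:lift}
Let $X$ be a manifold with the FPP and with finite fundamental group. Then every self-map $f$ of $X$ has a lift $\tilde f$ to the universal cover with $L(\tilde f)\neq0$.
\end{lem}

\begin{proof}
If $\dim X\le2$, the average of $L(\tilde f)$ over all lifts is $L(f)=1$. If $\dim X\ge3$, Wecken's theorem \cite{We42} says that a map whose fixed point classes all have index zero is homotopic to a map without fixed points. So $f$ has a class of non-zero index. This class is the image of the fixed point set of a lift $\tilde f$, and $L(\tilde f)$ is its index times the number of deck transformations commuting with $\tilde f$ (see \cite{Ji83}).
\end{proof}

\begin{theo}[Fadell--Husseini \cite{FH81}]\label{theo:FH}
Let $Y$ be a manifold of dimension $d\ge3$, with diagonal $\Delta\subset Y\times Y$. There are a local system $\cB$ of abelian groups on $Y\times Y$ and a class $\tau\in H^d(Y\times Y,Y\times Y\setminus\Delta;\cB)$ with the following property. For any $g\colon Y\to Y$ the group $H^d(Y;(\id,g)^*\cB)$ is free abelian on the Reidemeister classes of $g$, and its element $o(g):=(\id,g)^*\tau$ is zero if and only if $g$ is homotopic to a map without fixed points.
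\end{theo}


\section{A trace formula}\label{sec:trace}

This section is purely algebraic. Its one result will compute the class of the fixed locus of a family of self-maps.

\medskip

Let $H$ and $B$ be finite-dimensional, commutative, non-negatively graded $\Q$-algebras with $H_0=B_0=\Q$. We write $H_+$ and $B_+$ for the ideals of elements of positive degree, and $\aug\colon H\ot B\to B$ for the reduction modulo $H_+$. For a scalar $t$, let $\psi_t$ be the endomorphism of a graded algebra which multiplies the part of degree $j$ by $t^j$.

Let $\Phi$ be a graded $B$-algebra endomorphism of $H\ot B$, and let $\ph\colon H\to H$ be its reduction modulo $B_+$. Put $m=\dim_\Q(H\ot B)$.

\begin{lem}\label{lem:stable}
We have $\aug\,\Phi^{m+1}=\aug\,\Phi^m$.
\end{lem}

\begin{proof}
Consider the Fitting decomposition $H\ot B=\cR\oplus\cJ$, where $\cR=\im\Phi^m$ is a subalgebra on which $\Phi$ is an automorphism and $\cJ=\ker\Phi^m$. Both summands are free over the local ring $B$. Modulo $B_+$ they give the Fitting decomposition $H=R\oplus J$ of $\ph$, in which $J\subseteq H_+$ is an ideal. The map of $B$-algebras $\cR\to(H/J)\ot B$ commutes with $\aug$. It is bijective modulo $B_+$, hence bijective.

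Multiplication by an element $v$ on $(H/J)\ot B$ has $B$-linear trace $\dim(H/J)\,\aug(v)$. So $\aug|_{\cR}$ is a non-zero rational multiple of the trace of the $B$-algebra $\cR$. It is therefore invariant under the automorphism $\Phi|_{\cR}$.
\end{proof}

For $u\in H\ot B$ we denote by $u\Phi$ the $B$-linear operator $v\mapsto u\,\Phi(v)$.

\begin{prop}[Trace formula]\label{prop:trace}
For any $u\in H\ot B$ we have
\[
\tr_B(u\Phi)=\tr(\ph)\cdot\aug(\Phi^m(u)).
\]
\end{prop}

\begin{proof}
Both sides are $B$-linear in $u$. They agree at $u=1$, because $\tr_B(\Phi)$ has degree $0$. Neither changes when $u$ is replaced by $\Phi(u)$. For the right-hand side this is Lemma~\ref{lem:stable}. For the left-hand side it follows from cyclicity of the trace, since multiplication by $u$ followed by $\Phi$ is the operator $\Phi(u)\Phi$.

If $\ph-1$ is invertible on $H_+$, then $H\ot B=B+\im(\Phi-1)$ by Nakayama's lemma, and the formula follows. In general, replace $\Phi$ by $(\psi_t\ot\id)\circ\Phi$ with $t\in\Q$. The operator $\psi_t\ph-1$ is invertible on $H_+$ for all but finitely many $t$, and both sides of the formula are polynomials in $t$. So the formula also holds at $t=1$.
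\end{proof}

\begin{rem}
Classes of odd degree must be excluded. If $H$ and $B$ are exterior algebras on $x$ and $y$, and $\Phi(x)=x+y$, then $\aug(\Phi^j(x))=jy$ never stabilizes.
\end{rem}


\section{The fixed point property of products}\label{sec:products}

We now turn a self-map of $X\times Y$ without fixed points into a self-map of $Y$ whose obstruction class vanishes.

\begin{theo}\label{theo:product}
Let $X$ and $Y$ be manifolds with the FPP. Assume that $\pi_1(X)$ is finite and that the universal cover $\tilde X$ has no rational cohomology in odd degrees. Then $X\times Y$ has the FPP.
\end{theo}

\begin{proof}
If $\dim Y\le2$, then $Y$ also satisfies the assumption on $X$ and we may exchange the factors. If both have dimension at most $2$, the product is rationally acyclic. So let $d=\dim Y\ge3$, and suppose that $f=(f_1,f_2)\colon X\times Y\to X\times Y$ has no fixed point.

Let $p\colon\tilde X\to X$ be the covering map. Choose an oriented finite cover $q\colon\hat Y\to Y$ whose fundamental group is killed by the homomorphism $\pi_1(Y)\to\pi_1(X)$ coming from $f_1$. Put $E=\tilde X\times\hat Y$, with base point $(x_0,y_0)$ and projection $\pr\colon E\to\hat Y$. Then $f_1\circ(p\times q)$ lifts to a map $F\colon E\to\tilde X$. By Lemma~\ref{lem:lift}, after composing $F$ with a deck transformation we have
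\[
\la:=L\big(F(\,\cdot\,,y_0)\big)\neq0.
\]
Let $\Theta\colon E\to E$ be the map $(x,y)\mapsto(F(x,y),y)$. We apply section~\ref{sec:trace} to $H=H^*(\tilde X)$, $B=H^{\mathrm{even}}(\hat Y)$ and $\Phi=\Theta^*$. Define a section of $\pr$ by $s(y)=\Theta^m(x_0,y)$, so that $s^*=\aug\,\Phi^m$ on $H\ot B$.

Let $z\in H\ot B$ be the pull-back of the class of the diagonal of $\tilde X$ along $(x,y)\mapsto(x,F(x,y))$. If $(e_i)$ and $(e_i^\vee)$ are Poincar\'e dual bases of $H$, then $z=\sum_ie_i^\vee\Phi(e_i)$. By Proposition~\ref{prop:trace}, for every $u\in H\ot B$,
\[
\pr_!(uz)=\tr_B(u\Phi)=\la\,s^*(u)=\la\,\pr_!\big(u\,s_!(1)\big).
\]
The $B$-bilinear pairing $(u,v)\mapsto\pr_!(uv)$ is perfect, so
\begin{equation}\label{eq:fixclass}
z=\la\,s_!(1).
\end{equation}

For $y\in Y$, let $\sigma(y)\in X$ be obtained by applying $f_1(\,\cdot\,,y)$ to $p(x_0)$ exactly $m$ times. Define
\[
g\colon Y\to Y,\quad y\mapsto f_2(\sigma(y),y),\qquad
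\gamma\colon E\to Y\times Y,\quad(x,y)\mapsto\big(qy,f_2(px,qy)\big).
\]
Then $\gamma\circ s=(\id,g)\circ q$. Let $\kappa=\gamma^*\tau\in H^d(E;\gamma^*\cB\ot\Q)$, with $\tau$ as in Theorem~\ref{theo:FH}. The classes $z$ and $\kappa$ are supported on the closed sets $\{F(x,y)=x\}$ and $\gamma^{-1}(\Delta)$. These are disjoint since $f$ has no fixed point, so $z\kappa=0$. As $\tilde X$ is simply connected, $\gamma^*\cB$ is pulled back from $\hat Y$, and we can integrate over the fibre. By \eqref{eq:fixclass},
\[
0=\pr_!(z\kappa)=\la\,s^*\kappa=\la\,q^*o(g).
\]
By the transfer for $q$, the class $o(g)$ vanishes rationally. It lies in a free abelian group, so it is zero. Thus $Y$ has a self-map without fixed points, a contradiction.
\end{proof}

In particular, all powers of such a manifold $X$ have the FPP.

\begin{cor}\label{cor:product}
Let $X$ be a homogeneous space of a compact connected Lie group and let $Y$ be any manifold. Then $X\times Y$ has the FPP if and only if $X$ and $Y$ have it.
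\end{cor}

\begin{proof}
Both factors are retracts of the product. Conversely, let $X=G/K$ have the FPP. A topological generator of a maximal torus fixes a point of $X$, so $K$ has maximal rank. Then $G/K^0$ is simply connected and has no odd cohomology \cite{Bo53}, and Theorem~\ref{theo:product} applies.
\end{proof}


\section{The restriction to the Coxeter orbit}\label{sec:coxeter}

Our aim in this section is to replace an endomorphism of $H^*(G/K)$ by a self-map of a finite set.

\medskip

Let $G$ be a compact simple Lie group of rank $r$, and let $K\neq G$ be a closed connected subgroup containing a maximal torus $T$. Let $W_K\subset W$ be the Weyl groups, $V$ the complexified Lie algebra of $T$, and $S$ the symmetric algebra over $\Q$ of the characters of $T$. The ring $A=S^{W_K}$ is a polynomial ring. It is a free module over $S^W=\Q[P_1,\ldots,P_r]$, where the $P_i$ have degrees $d_1\le\cdots\le d_{r-1}<d_r=h$ and $h$ is the Coxeter number. By \cite{Bo53},
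\[
H:=H^*(G/K)=A/(P_1,\ldots,P_r).
\]
We grade $H$ by polynomial degree, so $H_j=H^{2j}(G/K)$. If $d'_1,\ldots,d'_r$ are the degrees of the generators of $A$, the Poincar\'e polynomial is
\begin{equation}\label{eq:poincare}
\cP_{G/K}(t)=\sum_j\dim(H_j)\,t^j=\prod_{i=1}^r\frac{1-t^{d_i}}{1-t^{d_i'}}.
\end{equation}

We use the following facts \cite[\S\S3.16--3.19]{Hu90}. Split the simple roots into two sets of pairwise orthogonal roots, and let $\sigma_1,\sigma_2$ be the products of the corresponding reflections. The Coxeter element $\sigma_1\sigma_2$ has an eigenvector $x_0\in V$ with eigenvalue $\zeta=e^{2\pi i/h}$, on which no root vanishes. The real and imaginary parts of $x_0$ span a plane $\Pi$. The group $\langle\sigma_1,\sigma_2\rangle$ acts on $\Pi$ as a dihedral group of order $2h$, and one of its open sectors lies in the open fundamental chamber.

Since $P_i(x_0)=\zeta^{d_i}P_i(x_0)$, we have $P_i(x_0)=0$ for $i<r$. We scale $x_0$ so that $P_r(x_0)=1$ and set
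\[
C=A/(P_1,\ldots,P_{r-1}),\qquad\cF=W_K\backslash Wx_0 .
\]
The ring $C$ is free over $\Q[P_r]$ and $C/(P_r)=H$. The Jacobian of the $P_i$ is a multiple of the product of the positive roots, so the fibre $Wx_0$ of $V\to V/W$ is reduced. Hence $(C\ot\C)/(P_r-1)$ is the ring of functions on $\cF$. A non-zero homogeneous element of $C$ is not a multiple of $P_r-1$, so $C$ is reduced. For $j<h$ we have $H_j=C_j$, and we regard its elements as functions on $\cF$.

Let $\ph$ be a graded endomorphism of $H$, and lift it to a graded endomorphism $\tph$ of $A$. For degree reasons $\tph$ preserves the ideal $(P_1,\ldots,P_{r-1})$. So it acts on $C$, where
\begin{equation}\label{eq:c}
\tph(P_r)=c\,P_r\quad\text{for some }c\in\Q.
\end{equation}

\begin{lem}\label{lem:coxeter}
\begin{enumerate}[(a)]
\item If $c=0$, then $\ph(H_+)=0$.
\item Let $c\neq0$, and choose $s\in\C$ with $s^hc=1$. There is a map $\phi\colon\cF\to\cF$ with
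\[
u\circ\phi=s^j\ph(u)\quad\text{for }u\in H_j,\ j<h.
\]
The non-zero eigenvalues of $\psi_s\ph$ are roots of unity, and $\tr(\psi_s\ph)$ is the number of fixed points of $\phi$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The map $\tph\colon C\to C$ factors through $H$. So it sends elements of positive degree to nilpotent elements, that is, to $0$.

(b) The endomorphism $\psi_s\tph$ of $C\ot\C$ is $\C[P_r]$-linear. Its specialization at $P_r=1$ is the pull-back along a map $\phi\colon\cF\to\cF$, and its specialization at $P_r=0$ is $\psi_s\ph$. It preserves degrees, so the coefficients of its characteristic polynomial are constants. Hence the two specializations have the same eigenvalues.
\end{proof}

\begin{cor}\label{cor:unit}
Let $f$ be a self-map of $G/K$ with $L(f)=0$, and let $\ph=f^*$. Then $c=\pm1$, and the non-zero eigenvalues of $\ph$ are roots of unity.
\end{cor}

\begin{proof}
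The eigenvalues of $\ph$ on $H_+$ are algebraic integers with sum $-1$. So $c\neq0$, and each non-zero eigenvalue has a positive power equal to a positive power of $c$. In particular $c\in\Z$. If a prime $p$ divided $c$, all these eigenvalues would lie in a prime ideal above $p$, and so would $-1$.
\end{proof}

\begin{rem}
For a Grassmannian, $C$ is the small quantum cohomology ring. In that case the lift $\tph$ and Lemma~\ref{lem:coxeter}(a) are in \cite[\S2]{Li26}.
\end{rem}


\section{Endomorphisms in type $A$}\label{sec:typeA}

For $G=SU(n)$ we omit one more relation. This gives an irreducible surface, on which the endomorphisms of $H$ can be read off.

\medskip

Let $n=n_1+\cdots+n_k$ with $k\ge2$ and $0<n_1<\cdots<n_k$. The group $W_K=S_{n_1}\times\cdots\times S_{n_k}$ permutes the variables $x_1,\ldots,x_n$ within consecutive blocks, and $H=\Q[x_1,\ldots,x_n]^{W_K}/(e_1,\ldots,e_n)$, where $e_j$ is the $j$-th elementary symmetric function. Let $Z\subset\C^n$ be defined by $e_1=\cdots=e_{n-2}=0$, and put
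\[
D=\Q[x_1,\ldots,x_n]^{W_K}/(e_1,\ldots,e_{n-2}).
\]
On $Z$ we have $\prod_i(z-x_i)=z^n+az+b$, with $\deg a=n-1$ and $\deg b=n$. Thus $C=D/(a)$. Taking $P_r=-b$, the orbit $\Omega=Wx_0$ consists of all orderings of the $n$-th roots of unity.

\begin{lem}\label{lem:surface}
The scheme $Z$ is an irreducible normal surface, smooth away from $0$.
\end{lem}

\begin{proof}
Let $(a,b)\neq(0,0)$. A multiple root of $z^n+az+b$ satisfies $(n-1)az+nb=0$. So there is at most one; it is non-zero, and therefore not triple. Hence a point of $Z\setminus\{0\}$ has at least $n-1$ distinct coordinates. The first $n-2$ power sums generate the ideal of $Z$, and by Vandermonde their differentials are independent at such a point. So $Z$ is a complete intersection of dimension $2$ which is smooth away from $0$. By Serre's criterion it is normal. Being a cone it is connected, hence irreducible.
\end{proof}

The next lemma uses absolute values at roots of unity, as does, in a different way, Lin's argument for Grassmannians \cite[\S\S3--4]{Li26}.

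\begin{lem}\label{lem:modulus}
Let $g$ be a common divisor of the $n_i$. Let $y\in D_g\ot\C$ be such that $y^{n/g}$ is a non-zero constant on $\Omega$. Then $g=n_1=1$ and $y\in\C x_1$.
\end{lem}

\begin{proof}
We have $g\le n_1$ and $2g\le n_k$, so $g\le n-2$. Put $l=n-n_k$. The power sums of degree at most $g$ in all the variables vanish on $Z$. So we can eliminate the last block, and write $y$ as a $W_K$-invariant polynomial in $x_1,\ldots,x_l$.

If all but one of $x_1,\ldots,x_l$ are fixed at distinct $n$-th roots of unity, the remaining one still takes $n_k+1$ values on $\Omega$. By induction on the number of variables, a polynomial in $x_1,\ldots,x_l$ of degree at most $n_k$ which vanishes on $\Omega$ is therefore zero.

Fix $i\le l$ and write $y=\sum_jy_jx_i^j$, where the $y_j$ do not involve $x_i$. Fix the other variables as above. On the circle $|x_i|=1$, the function $|y|^2$ is a trigonometric polynomial of degree at most $g$. It takes one value at more than $2g$ points, so it is constant. A polynomial of constant modulus on the circle is a monomial. Thus, for $j\neq j'$, the product $y_jy_{j'}$ vanishes on $\Omega$. Its degree is at most $2g\le n_k$, so it is zero, and only one $y_j$ is non-zero.

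As $i$ was arbitrary, $y$ is a monomial. It is $W_K$-invariant of degree $g\le n_1$, so $g=n_1$ and $y\in\C\,x_1\cdots x_g$. Any two $n$-th roots of unity occur as values of $x_1$ on $\Omega$ with the same $x_2,\ldots,x_g$. So they all have the same $(n/g)$-th power, and $g=1$.
\end{proof}

\begin{lem}\label{lem:auto}
If $k\ge3$, every graded automorphism $\tph$ of $D$ which preserves the ideal $(a,b)$ is of the form $\psi_t$ with $t\in\Q$.
\end{lem}

\begin{proof}
Write $\tph(a)=c'a$ and $\tph(b)=c(b+\ell a)$, with $c,c'\in\Q^\times$ and $\ell\in D_1$. We first show that $\ell=0$.

Differentiating $x_i^n+ax_i+b=0$ and multiplying by $dx_i$ gives $dx_i\wedge db+x_i\,dx_i\wedge da=0$ on $Z\setminus\{0\}$. Any $\omega\in D_1$ is of the form $\sum_i\la_ix_i$ with $\la_i$ constant on the blocks. With $v=\tfrac12\sum_i\la_ix_i^2\in D_2$ we get
\begin{equation}\label{eq:twoform}
d\omega\wedge db+dv\wedge da=0.
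\end{equation}
This is an identity of rational $2$-forms on $Z/W_K$. Apply $\tph$ to the identity for $\tph^{-1}(\omega)$, divide by $c$, and subtract \eqref{eq:twoform}. We obtain
\begin{equation}\label{eq:difference}
a\,d\omega\wedge d\ell+(\ell\,d\omega+dw)\wedge da=0\quad\text{for some }w\in D_2.
\end{equation}
At a non-zero point of $Z$ with $a=0$, the functions $a$ and $b$ are local coordinates, and the Euler vector field is tangent to the curve $a=0$. By \eqref{eq:difference} the form $\ell\,d\omega+dw$ kills this field there, that is, $\ell\omega+2w=0$. The ring $D/(a)$ is reduced and $\deg a>2$, so $w=-\tfrac12\ell\omega$ in $D$. Now \eqref{eq:difference} reads
\[
a\,d\omega\wedge d\ell+\tfrac12(\ell\,d\omega-\omega\,d\ell)\wedge da=0,
\]
and contraction with the Euler field gives $\tfrac{n+1}2\,a\,(\omega\,d\ell-\ell\,d\omega)=0$. Since $Z$ is irreducible, $\ell$ is proportional to every non-zero $\omega\in D_1$. As $\dim D_1=k-1\ge2$, we conclude that $\ell=0$.

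The branch curve of $(a,b)\colon Z/W_K\to\C^2$ is the discriminant curve
\[
n^nb^{n-1}+(1-n)^{n-1}a^n=0.
\]
It is preserved by $(a,b)\mapsto(c'a,cb)$, so $c^{n-1}=c'^{\,n}$. With $t=c/c'$ this means $c'=t^{n-1}$ and $c=t^n$. Hence $\psi_t^{-1}\tph$ induces an automorphism of the field $\C(Z)^{W_K}$ over $\C(a,b)$. By Lemma~\ref{lem:surface}, $\C(Z)$ is a Galois extension of $\C(a,b)$ with group $S_n$. The $n_i$ being distinct, $W_K$ is its own normalizer in $S_n$, so this automorphism is trivial.
\end{proof}

\begin{prop}\label{prop:endo}
Let $\ph$ be a graded endomorphism of $H$. Then either $\ph=\psi_t$ for some $t\in\Q$, or $n_1=1$ and $\ph(H)\subseteq\Q[x_1]$.
\end{prop}

\begin{proof}
A lift $\tph$ acts on $D$, with $\tph(a)=c'a$ and $\tph(b)=cb+\ell a$ for some $c'\in\Q$ and $\ell\in D_1$. Here $c$ is as in \eqref{eq:c}. If $c=0$, then $\ph=\psi_0$ by Lemma~\ref{lem:coxeter}(a). So let $c\neq0$.

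Suppose that $c'\neq0$. Then $\tph(a)$ and $\tph(b)$ generate the ideal $(a,b)$, so the induced self-map of the irreducible surface $Z/W_K$ is finite, hence surjective. Therefore $\tph$ is injective on $D$, and bijective degree by degree. For $k\ge3$ we apply Lemma~\ref{lem:auto}. For $k=2$ we apply Hoffman's theorem \cite[Theorem~1.1]{Ho84}: if $n_1\neq n_2$, a graded endomorphism of $H$ which is non-zero on $H_1$ is some $\psi_t$.

Suppose that $c'=0$. Then the morphism $\pi\colon Z\to Z/W_K$ given by $\tph$ lands in the curve $a=0$. Its image is irreducible and not a point, so it is the image of a line $\C x$ with $x\in\Omega$. Let $\mu_g\subset\C^\times$ be the stabilizer of the class $[x]\in Z/W_K$. It permutes the coordinates of $x$ in each block freely, so $g$ divides every $n_i$. The normalization of the image of $\pi$ is $\C/\mu_g$, and $\pi$ lifts to it because $Z$ is normal. In other words, there is $y\in D_g\ot\C$ such that $\pi(z)=[sx]$ whenever $s^g=y(z)$. Evaluating $b$ gives $cb+\ell a=-y^{n/g}$, so $y^{n/g}=c$ on $\Omega$. By Lemma~\ref{lem:modulus}, $g=n_1=1$ and $y\in\C x_1$. Finally, $\tph(u)=u(x)y^j$ for $u\in D_j$.
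\end{proof}

\begin{cor}\label{cor:flags}
The spaces in the families \textup{(i)} and \textup{(ii)} have the FPP.
\end{cor}

\begin{proof}
Both $F_\C(n_1,\ldots,n_k)$ and $F_\HH(n_1,\ldots,n_k)$ have cohomology ring $H$; in the second case $x_i$ stands for the square of a class of degree $2$. Let $f$ be a self-map. By Proposition~\ref{prop:endo}, there are two possibilities.
\begin{itemize}
\item $f^*=\psi_t$, and $L(f)=\cP(t)$, where $\cP$ is the polynomial \eqref{eq:poincare} of $F_\C(n_1,\ldots,n_k)$.
\item $n_1=1$, $f^*(x_1)=tx_1$, and $L(f)=1+t+\cdots+t^{n-1}$.
\end{itemize}
In both cases $L(f)=0$ forces $t=-1$.

In the family (i) we have $\sum_i\lfloor n_i/2\rfloor=\lfloor n/2\rfloor$, so $\cP(-1)\neq0$. Moreover $n$ is odd if $n_1=1$. Hence $L(f)\neq0$.

In the family (ii) we exclude $t=-1$ by the classical argument for $\HH P^n$. The integral cohomology is torsion free, and the integral classes $s_j=x_1^j+\cdots+x_{n_1}^j$ would satisfy $f^*s_1=-s_1$ and $f^*s_2=s_2$. The first Steenrod power modulo $3$ sends $s_1$ to $2s_2$ and commutes with $f^*$, so $s_2\equiv0$ modulo $3$. But $n_k\ge2$, so the flag manifold contains an $\HH P^2$ on which the first tautological bundle is the Hopf bundle plus a trivial one. There $s_2$ generates $H^8(\HH P^2;\Z)$.
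\end{proof}


\section{The exceptional spaces}\label{sec:exceptional}

We return to the notation of section~\ref{sec:coxeter}. The spaces (iii) are treated by a parity argument, and the spaces (iv) by exhibiting a fixed point in $\cF$.

\begin{lem}\label{lem:divides}
The number of non-zero eigenvalues of a graded endomorphism of $H$, counted with multiplicity, divides $\dim H$.
\end{lem}

\begin{proof}
Let $H=R\oplus J$ be the Fitting decomposition; the number in question is $\dim R$. Choose homogeneous generators $y_1,\ldots,y_p$ of the algebra $R$ and a homogeneous basis $z_1,\ldots,z_q$ of the ideal $J$. The kernel $I$ of $\Q[y,z]\to H$ is the direct sum of $I\cap\Q[y]$ and $I\cap(z)$. So it has a minimal set of homogeneous generators consisting of elements $a_i\in\Q[y]$ and $b_j\in(z)$. As $H$ is a complete intersection, they form a regular sequence of length $p+q$.

Setting $z=0$ gives $R=\Q[y]/(a_i)$. This ring is Artinian and the $a_i$ are a regular sequence, so there are exactly $p$ of them. Then there are $q$ elements $b_j$, and $H/(y)=\Q[z]/(b_j(0,z))$ is an Artinian complete intersection too. The dimension of each of these three rings is the product of the degrees of its equations divided by the product of the degrees of its variables. Hence $\dim H=\dim R\cdot\dim H/(y)$.
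\end{proof}

\begin{prop}\label{prop:odd}
The spaces \textup{(iii)} have the FPP.
\end{prop}

\begin{proof}
For these spaces $\dim H=|W/W_K|$ equals $3$, $3$, $27$ and $135$, and the generators of $A$ have degrees
\[
(2,2),\quad(2,4,6,8),\quad(1,2,4,5,6,8),\quad(2,4,6,8,8,10,12,14).
\]
We claim that $H_+/H_+^2$ has dimension at most $1$ in each degree. For $G_2$ the relation $P_1$ removes one generator. For $E_8$ we must check that the invariant $P_2$ of degree $8$ is indecomposable in $A$. If it were not, it would be a polynomial in $x_1^2,\ldots,x_8^2$ in the usual coordinates, hence invariant under $x_1\mapsto-x_1$. This reflection and the one in the root $\tfrac12(1,\ldots,1)$ generate an infinite group, since the angle $\vartheta$ between the mirrors has $4\cos^2\vartheta=\tfrac12$, which is not an algebraic integer. The Lie algebra of the stabilizer of $P_2$ in $O(V)$ would then be a non-zero $W$-submodule of the irreducible module $\Lambda^2V$. So $P_2$ would be $SO(V)$-invariant, hence a multiple of $P_1^4$, which is absurd.

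By the claim, all eigenvalues of a graded endomorphism of $H$ are rational. If $L(f)=0$, the non-zero eigenvalues of $f^*$ are then $\pm1$ by Corollary~\ref{cor:unit}. Their number is odd by Lemma~\ref{lem:divides}, so their sum cannot be zero.
\end{proof}

Now let $G$ be $F_4$, $E_6$, $E_7$ or $E_8$, with highest root $\theta$. It is a fundamental weight, and $h$ is even. The roots orthogonal to $\theta$ form an irreducible system of rank $r-1$, of type $C_3$, $A_5$, $D_6$ or $E_7$. Together with $\pm\theta$ they are the roots of the subgroup $K$ in (iv). Hence $W_K$ is the stabilizer of $\{\pm\theta\}$, and $H_2$ is spanned by $u=\theta^2$. The map $wx_0\mapsto\pm w^{-1}\theta$ identifies $\cF$ with the set of pairs $\pm\al$ of long roots, and $u$ with the function $\pm\al\mapsto\al(x_0)^2$. In particular $u$ has no zero on $\cF$.

\begin{lem}\label{lem:extreme}
Let $x,x'\in\cF$ be points at which $|u|$ is maximal. Then $u(x')/u(x)$ is a power of $\zeta^2$, and $u(x')=u(x)$ implies $x'=x$.
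\end{lem}

\begin{proof}
Let $\al$ be a long root with $|\al(x_0)|$ maximal. Then $\al(x_0)$ is a vertex of the convex hull in $\C$ of the values of the long roots at $x_0$. So there is a non-empty open set of vectors $v\in\Pi$ with $\al(v)\ge\beta(v)$ for all long roots $\beta$. Take such a $v$ in an open sector, and write $v=wv_0$ with $w\in\langle\sigma_1,\sigma_2\rangle$ and $v_0$ in the open fundamental chamber. The only root which is maximal at $v_0$ is $\theta$. Hence $\al=w\theta$, and no other long root has the same value at $x_0$. This gives the second statement.

The root $\theta$ is orthogonal to all simple roots but one, so it is fixed by $\sigma_1$ or by $\sigma_2$. We may therefore take $w$ to be a power of $\sigma_1\sigma_2$, which gives the first statement.
\end{proof}

\begin{lem}\label{lem:minus}
No self-map $f$ of a space \textup{(iv)} satisfies $f^*u=-u$.
\end{lem}

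\begin{proof}
The factor $Sp(1)$ of $K$ defines an $SO(3)$-bundle on $G/K$, whose first Pontryagin class pulls back to $\theta^2$ on $G/T$. If $f^*u=-u$, then $G/T$ carries an $SO(3)$-bundle with $p_1=-\theta^2$, because $H^*(G/T;\Z)$ is torsion free. The first Steenrod power modulo $3$ sends $p_1$ to $2p_1^2$ for every $SO(3)$-bundle. Applying this to both bundles gives $\theta^4\equiv0$ modulo $3$.

On the other hand, let $i_1,i_2,i_3,i_4$ be a path in the Dynkin diagram starting at the node of the fundamental weight $\theta$. By Chevalley's formula, the value of $\theta^4$ on the Schubert variety of $s_{i_4}s_{i_3}s_{i_2}s_{i_1}$ is $1$ in type $E$ and $1\cdot1\cdot2\cdot2=4$ in type $F_4$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:wolf}
The spaces \textup{(iv)} have the FPP.
\end{prop}

\begin{proof}
Suppose that $L(f)=0$. By Corollary~\ref{cor:unit}, $c=\pm1$ and $f^*u=tu$ with $t\in\{0,\pm1\}$. With $s$ and $\phi$ as in Lemma~\ref{lem:coxeter}(b), we have $u\circ\phi=s^2tu$. Since $u$ has no zero on $\cF$, we get $t\neq0$, and so $t=1$ by Lemma~\ref{lem:minus}.

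Let $x\in\cF$ be a point at which $|u|$ is maximal. As $|s|=1$, so is $\phi(x)$. By Lemma~\ref{lem:extreme}, $s^2$ is a power of $\zeta^2$, whence $s^h=1$ and $c=1$. We may thus choose $s=1$, and then $\phi(x)=x$ by the same lemma. But for $s=1$ the number of fixed points of $\phi$ is $L(f)=0$, a contradiction.
\end{proof}


\section{The classification}\label{sec:class}

It remains to exclude all other spaces. Two kinds of self-maps suffice: right translations, and the automorphism of $G$ which inverts a maximal torus.

\begin{theo}\label{theo:class}
Let $G$ be a compact connected Lie group and let $K$ be a closed subgroup such that $X=G/K$ is simply connected. The following are equivalent:
\begin{enumerate}[\indent(1)]
\item $X$ has the fixed point property;
\item $K$ has maximal rank, $N_G(K)=K$, and $\sum_j(-1)^j\dim H^{2j}(X)\neq0$;
\item $X$ is a product of spaces from the list \textup{(i)--(iv)} of the introduction.
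\end{enumerate}
\end{theo}

\begin{proof}
(3)$\Rightarrow$(1). The factors have the FPP by Corollary~\ref{cor:flags} and Propositions~\ref{prop:odd} and~\ref{prop:wolf}. Their product has it by Corollary~\ref{cor:product}.

\medskip

(1)$\Rightarrow$(2). The group $K$ is connected. As in the proof of Corollary~\ref{cor:product}, it contains a maximal torus $T$. Right translation by an element of $N_G(K)\setminus K$ would have no fixed point. An automorphism of $G$ which inverts $T$ preserves $K$ and acts on $H^{2j}(X)$ by $(-1)^j$. Its Lefschetz number is non-zero by Lemma~\ref{lem:lift}.

\medskip

(2)$\Rightarrow$(3). We use the description of connected subgroups of maximal rank in \cite{BS49}. The space $X$ is a product of spaces $G_i/K_i$ with $G_i$ simple, and each of them satisfies (2). So assume that $G$ is simple and $K\neq G$. By \eqref{eq:poincare}, the last condition in (2) says that $W$ and $W_K$ have equally many odd degrees. The group $U(l)$ has $\lceil l/2\rceil$ odd degrees and $Sp(l)$ has none. The group $SO(l)$ has one if $l\equiv2\bmod4$, and none otherwise.

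\smallskip

\noindent\emph{Classical groups.} In type $A$ we have $X=F_\C(n_1,\ldots,n_k)$. The condition on the normalizer makes the $n_i$ distinct, and the condition on degrees allows at most one odd $n_i$. For $G=Sp(n)$, the subgroup $K$ is a product of unitary and symplectic groups. Unitary factors are excluded by degrees, and we get the family (ii).

For $G=SO(n)$ with $n\ge7$ we have $K=\prod_iU(l_i)\times\prod_jSO(m_j)$, with $l_i\ge2$, $m_j\ge1$ and $\sum 2l_i+\sum m_j=n$. If there are two orthogonal factors, the product of a reflection in each of them lies in $N_G(K)\setminus K$. Otherwise there is a unitary factor. Counting odd degrees then forces $n\equiv2\bmod4$ and $K=U(2)\times SO(n-4)$, but this group has two odd degrees. So types $B$ and $D$ contribute nothing.

\smallskip

\noindent\emph{Exceptional groups.} Let $M$ be a maximal proper connected subgroup containing $K$. Since $\cP_{G/K}=\cP_{G/M}\cP_{M/K}$, we have $\cP_{G/M}(-1)\neq0$, and the pair $(M,K)$ satisfies (2). The possible types of $M$ are as follows.
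\[
\begin{array}{c|c|c}
G&\cP_{G/M}(-1)\neq0&\cP_{G/M}(-1)=0\\ \hline
G_2&A_1A_1&A_2\\
F_4&B_4,\ C_3A_1&A_2A_2\\
E_6&D_5T_1,\ A_5A_1&A_2A_2A_2\\
E_7&D_6A_1&A_7,\ A_5A_2,\ E_6T_1\\
E_8&D_8,\ E_7A_1&A_8,\ A_4A_4,\ E_6A_2
\end{array}
\]
The middle column gives the spaces (iii) and (iv), so it suffices to show that $K=M$.

By the classical case, $K$ contains every simple factor of $M$ of type $A_1$, $B$ or $D$. This settles $G_2$ and $E_7$. If $K\neq M$, then $M$ is of type $C_3A_1$, $A_5A_1$ or $E_7A_1$. By the cases already treated, $K$ is obtained by replacing the larger factor by $C_2A_1$, $A_3A_1T_1$ or $D_6A_1$ respectively. In each case the roots of $K$ are $\pm\theta$, $\pm\beta$ and all roots orthogonal to both, where $\beta$ is a long root orthogonal to $\theta$. The roots orthogonal to $\theta$ form an irreducible system, so $W$ is transitive on ordered pairs of orthogonal long roots. An element of $W$ which exchanges $\theta$ and $\beta$ preserves the roots of $K$ and does not lie in $W_K$. This contradicts $N_G(K)=K$.
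\end{proof}

\begin{example}
Any product of quaternionic projective spaces $\HH P^n$ with $n\ge2$, of complex projective spaces $\C P^{2n}$ and of copies of $E_8/E_7Sp(1)$ has the FPP. No simply connected homogeneous space of $\Spin(n)$, $n\ge7$, has it, except the point.
\end{example}

Corollary~\ref{cor:product} holds for every fundamental group, but Theorem~\ref{theo:class} does not cover spaces which are not simply connected, and we do not classify those. There are more examples among them: $G/N_G(T)$ is rationally acyclic, so it has the FPP for every $G$.


\begin{thebibliography}{DHZ}

\bibitem[Bo53]{Bo53} A.~Borel, \emph{Sur la cohomologie des espaces fibr\'es principaux et des espaces homog\`enes de groupes de Lie compacts}, Ann. of Math. (2) \textbf{57} (1953), 115--207.

\bibitem[BS49]{BS49} A.~Borel and J.~de Siebenthal, \emph{Les sous-groupes ferm\'es de rang maximum des groupes de Lie clos}, Comment. Math. Helv. \textbf{23} (1949), 200--221.

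\bibitem[DHZ]{DHZ} H.~Duan, R.~Huang and X.~Zhao, \emph{A classification of self-maps of generalized Grassmannians}, arXiv:2608.25355.

\bibitem[FH81]{FH81} E.~Fadell and S.~Husseini, \emph{Fixed point theory for non simply connected manifolds}, Topology \textbf{20} (1981), 53--92.

\bibitem[GH82]{GH82} H.~Glover and W.~Homer, \emph{Fixed points on flag manifolds}, Pacific J. Math. \textbf{101} (1982), 303--306.

\bibitem[Ho84]{Ho84} M.~Hoffman, \emph{Endomorphisms of the cohomology of complex Grassmannians}, Trans. Amer. Math. Soc. \textbf{281} (1984), 745--760.

\bibitem[HH84]{HH84} M.~Hoffman and W.~Homer, \emph{On cohomology automorphisms of complex flag manifolds}, Proc. Amer. Math. Soc. \textbf{91} (1984), 643--648.

\bibitem[Hu90]{Hu90} J.~Humphreys, \emph{Reflection groups and Coxeter groups}, Cambridge University Press, 1990.

\bibitem[Hu77]{Hu77} S.~Husseini, \emph{The products of manifolds with the f.p.p. need not have the f.p.p.}, Amer. J. Math. \textbf{99} (1977), 919--931.

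\bibitem[Ji83]{Ji83} B.~Jiang, \emph{Lectures on Nielsen fixed point theory}, Contemp. Math. \textbf{14}, Amer. Math. Soc., 1983.

\bibitem[Ku30]{Ku30} K.~Kuratowski, \emph{Probl\`eme 49}, Fund. Math. \textbf{15} (1930), 356.

\bibitem[KS17]{KS17} S.~Kwasik and F.~Sun, \emph{Manifolds with the fixed point property and their squares}, 2017.

\bibitem[Li26]{Li26} W.~Lin, \emph{Cohomology endomorphisms and the fixed point property of flag manifolds}, arXiv:2611.35297.

\bibitem[ON74]{ON74} L.~O'Neill, \emph{On the fixed point property for Grassmann manifolds}, Ph.D. thesis, Ohio State University, 1974.

\bibitem[Pa86]{Pa86} S.~Papadima, \emph{Rigidity properties of compact Lie groups modulo maximal tori}, Math. Ann. \textbf{275} (1986), 637--652.

\bibitem[We42]{We42} F.~Wecken, \emph{Fixpunktklassen. III}, Math. Ann. \textbf{118} (1942), 544--577.

\end{thebibliography}

\end{document}
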